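\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sK}{\mathcal K}
\newcommand{\bK}{\overline{\mathcal K}}
\newcommand{\sO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\gt}{\mathfrak t}
\newcommand{\gc}{\mathfrak c}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gm}{\mathfrak m}
\newcommand{\bW}{\mathsf W}
\newcommand{\bO}{\mathbf O}
\newcommand{\bP}{\mathbf P}
\DeclareMathOperator{\RT}{RT}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ad}{Ad}
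\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Pf}{Pf}

\title[Reduction types at every depth]{Reduction types at every depth and Mazur's inequality for loop Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which regular semisimple conjugacy classes of a possibly twisted loop Lie algebra meet a given Moy--Prasad lattice. For every reductive group, every point of the building and every depth, the image of the lattice in the adjoint quotient is the closure of the image of the lattice of the same depth in a single maximal torus. This extends the Kazhdan--Lusztig map to all Moy--Prasad quotients and describes the minimal reduction types in each of them. We then prove that the converse of Mazur's inequality holds exactly for the classical types and $G_2$. For classical groups, split or ramified, the criterion is an explicit condition on the characteristic polynomial.
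\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a complex connected reductive group $G$, a pinning of $G$ with maximal torus $T$ and Weyl group $\bW$, and an automorphism $\sigma$ of finite order preserving the pinning. Write $\g$ and $\gt$ for the Lie algebras and $\chi:\g\to\gc=\gt/\bW$ for the adjoint quotient. Let $\bK$ be the algebraic closure of $\sK=\C(\!(t)\!)$, with its automorphism $\tau:t^\nu\mapsto e^{2\pi i\nu}t^\nu$, and put
\[
LG=\{g\in G(\bK)\mid \tau g=\sigma g\},\qquad L\g=\{\gamma\in\g\otimes\bK\mid\tau\gamma=\sigma\gamma\}.
\]
For $\sigma=1$ these are the usual loop group and loop algebra. Every connected reductive group over $\sK$ comes from some pair $(G,\sigma)$.

\subsection{Reduction types and Mazur's inequality}

\subsubsection{Reduction types}

Given $x\in X_*(T)^\sigma\otimes\mathbb R$, assign the degree $\alpha(x)+j$ to $\g_\alpha t^j$, where $\alpha$ is a root or zero. For $r\in\mathbb R$, the \emph{Moy--Prasad lattice} $\g_{x,r}\subset L\g$ \cite{MP94} consists of the elements all of whose terms have degree $\ge r$. Strict inequality defines $\g_{x,r+}$. The parahoric subgroup $\bP_x\subset LG$ acts on $V_{x,r}=\g_{x,r}/\g_{x,r+}$ through its reductive quotient $G_x$. Every Vinberg representation, and in particular the tangent space of every symmetric space, is of this form.

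To a regular semisimple $\gamma\in L\g$, Goresky, Kottwitz and MacPherson \cite{GKM06} attach the generalized affine Springer fiber
\[
X_{x,r}(\gamma)=\{g\bP_x\in LG/\bP_x\mid \Ad(g^{-1})\gamma\in\g_{x,r}\}.
\]

\begin{definition}
A nilpotent $G_x$-orbit $\bO\subset V_{x,r}$ is a \emph{reduction type} of $\gamma$ at $(x,r)$ if some conjugate of $\gamma$ lies in $\g_{x,r}$ and maps to $\bO$. The set of these orbits, ordered by closure, is written $\RT_{x,r}(\gamma)$. The preimage of $\overline{\bO}$ in $\g_{x,r}$ is written $\g_{\bO}$.
\end{definition}

We ask when $X_{x,r}(\gamma)$ is non-empty, and what the minimal elements of $\RT_{x,r}(\gamma)$ are. Over a $p$-adic field, questions of the same kind govern Shalika germs and wave-front sets; see \cite{Tsa23}.

\subsubsection{Depth zero}

Take $\sigma=1$ and $(x,r)=(0,0)$. Kazhdan and Lusztig \cite{KL88} sent an orbit $\bO$ to the class $\KL(\bO)$ in $\bW$ that labels the centralizer of a generic lift of $\bO$. Yun \cite{Yun21} introduced reduction types and used them to prove that $\KL$ is injective. His key step compares the characteristic polynomials of the lifts of $\bO$ with those of a torus of type $\KL(\bO)$, and it rests on a flatness theorem for arc spaces \cite{BKV22}. Related results for other parahoric subgroups, still at depth zero, are in \cite{FKV,Chu24}.

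Yun conjectured that a topologically nilpotent $\gamma$ has only one minimal reduction type at $(0,0)$, and proved this in types A, C and $G_2$. Wang, Wen and Wen \cite{WWW26} completed the classical types. They read off the minimal type from the Newton polygon of $\gamma$ and from certain square conditions due to Spaltenstein \cite{Spa88}. The same conditions describe the local Hitchin bases of \cite{BK18,BDDP23}. At a general point of the building uniqueness is false (Example~\ref{ex:two}), so one wants a criterion that applies to each orbit separately. We know of no earlier such criterion at non-integral depth.

\subsubsection{Mazur's inequality}

For a bounded set $Y\subset L\g$ and an invariant polynomial $f\in\bK[\g]^G$, put $\ord_Y(f)=\min_{\eta\in Y}\ord f(\eta)$. If $\gamma$ has a conjugate in $Y$, then clearly
\begin{equation}\label{eq:Mazur}
\ord f(\gamma)\ \ge\ \ord_Y(f)\qquad\text{for all } f\in\bK[\g]^G.
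\end{equation}
For the coefficients of the characteristic polynomial, this says that the Newton polygon of $\gamma$ lies above a polygon attached to $Y$. We therefore call \eqref{eq:Mazur} \emph{Mazur's inequality} for $Y$. For $F$-crystals, the converse of Mazur's inequality holds for all split groups \cite{KR03,Gas10}.

\subsection{Main results}

For $w\in\bW\sigma$, put
\[
L\gt_w=\{y\in\gt\otimes\bK\mid\tau y=wy\},\qquad \gt_{w,r}=\{y\in L\gt_w\mid\ord y\ge r\},
\]
and define $\gt_{w,r+}$ by strict inequality. Let $C_{w,r}$ and $C_{w,r+}$ be the Zariski closures of $\chi(\gt_{w,r})$ and $\chi(\gt_{w,r+})$, in the sense of \S\ref{ss:quotient}. These sets involve only the action of $\bW\sigma$ on $\gt$.

\begin{theorem}\label{thm:main}
Let $(G,\sigma)$, $x$ and $r$ be arbitrary.
\begin{enumerate}
\item There is a unique $\bW$-conjugacy class $[w]$ in $\bW\sigma$ such that
\[
\chi(\g_{x,r})=C_{w,r}.
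\]
For regular semisimple $\gamma$, the fiber $X_{x,r}(\gamma)$ is non-empty if and only if $\chi(\gamma)\in C_{w,r}$.
\item For each nilpotent orbit $\bO\subset V_{x,r}$ there is a unique class $\KL_{x,r}(\bO)$ such that
\[
\chi(\g_{\bO})=C_{\KL_{x,r}(\bO),\,r+}.
\]
The minimal elements of $\RT_{x,r}(\gamma)$ are the minimal orbits $\bO$ for which this set contains $\chi(\gamma)$.
\end{enumerate}
\end{theorem}

For $\sigma=1$, the map $\KL_{0,0}$ is the Kazhdan--Lusztig map. The proof uses neither flatness nor a case distinction. One consequence is that the right side of \eqref{eq:Mazur} is a monomial valuation in the eigencoordinates of $w$ (Corollary~\ref{cor:Chevalley}). Our second theorem decides when this valuation alone controls non-emptiness.

\begin{theorem}\label{thm:Mazur}
Let $\g$ be simple. The following are equivalent.
\begin{enumerate}
\item For all $x$ and $r$, every regular semisimple element that satisfies Mazur's inequality for $\g_{x,r}$ has a conjugate in $\g_{x,r}$.
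\item The pair $(\g,\sigma)$ has type $A_n$, $B_n$, $C_n$, $D_n$, ${}^2A_n$, ${}^2D_n$ or $G_2$.
\end{enumerate}
In these types the same holds for all the sets $\g_{\bO}$. In type $E_6$ it fails already at $(x,r)=(0,0)$, for the orbit $2A_2$.
\end{theorem}

For classical groups we can say exactly what has to be checked. Let $\g$ be $\mathfrak{gl}_n$, $\mathfrak{sp}_{2n}$ or $\mathfrak{so}_n$, with $\sigma$ trivial or the standard outer involution. Write the characteristic polynomial of $\gamma$, divided by $\lambda$ in type B, as $\sum_{k=0}^Na_k\lambda^{N-k}$. Its Newton polygon is the largest convex function on $[0,N]$ whose value at each $k$ is at most $\ord a_k$.

Choose an $\sO$-basis $(\beta_j)$ of $\g_{x,r}$, and let $P$ be the Newton polygon of $\xi=\sum_j\xi_j\beta_j$ for general $\xi_j\in\C$. Let $E=[k_0,k_1]$ be an edge of $P$, of slope $\nu$. Define $m$ to be the order of the group
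\begin{equation}\label{eq:m}
\langle e^{2\pi i\nu}\rangle\ \text{ in type } A,\qquad \langle -e^{2\pi i\nu}\rangle\ \text{ in type } {}^2A,\qquad \langle -1,e^{2\pi i\nu}\rangle\ \text{ otherwise}.
\end{equation}
Then $l_E=(k_1-k_0)/m$ is an integer, and we set
\begin{equation}\label{eq:gr}
\gr_E(\gamma)=\sum_{j=0}^{l_E}(a_{k_0+jm})_{P(k_0+jm)}\,X^{l_E-j}\in\C[X].
\end{equation}
Let $q_E$ be the number of double roots of $\gr_E(\xi)$ for general $\xi_j$. Both $P$ and the $q_E$ are obtained from a single determinant.

\begin{theorem}\label{thm:classical}
A regular semisimple $\gamma$ has a conjugate in $\g_{x,r}$ if and only if
\begin{enumerate}
\item $\ord a_k\ge P(k)$ for all $k$, and
\item for each edge $E$ we have $\gr_E(\gamma)=A^2B$ for some $A,B\in\C[X]$, possibly zero, with $\deg A\le q_E$ and $\deg B\le l_E-2q_E$.
\end{enumerate}
In types $D$ and ${}^2D$, conjugacy is understood here under the full orthogonal group.
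\end{theorem}

Proposition~\ref{prop:leading} keeps track of the Pfaffian and so treats special orthogonal conjugacy as well. By Lemma~\ref{lem:orbit}, the theorem also gives the minimal reduction types at every $(x,r)$. For $\mathfrak{gl}_n$ the second condition is vacuous, and the first has a closed form (Corollary~\ref{cor:GL}).

The scope of these results has two limits. We decide which orbit closures a conjugacy class meets, but not whether it meets a given non-minimal orbit. We also do not prove Yun's uniqueness conjecture in the exceptional types.

\subsection{Plan of the paper}

Section~\ref{sec:prelim} collects facts on the adjoint quotient and on families whose discriminant has constant order. Section~\ref{sec:KL} proves Theorem~\ref{thm:main}. In Section~\ref{sec:classical} we compute all the sets $C_{w,r}$ in the classical types and in $G_2$. Section~\ref{sec:exceptional} gives one construction that yields counterexamples in the six remaining types, and finishes the proof of Theorem~\ref{thm:Mazur}.

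\vspace{0.3cm}
\paragraph{\textbf{Notations}}
\begin{itemize}
\item $\sO=\C[\![t]\!]$, and $\ord t=1$. The order of a vector is the least order of its coordinates.
\item For $a\in\bK$, the coefficient of $t^\nu$ in $a$ is $(a)_\nu$.
\item $\Phi$ is the root system, and $\Delta=\prod_{\alpha\in\Phi}\alpha$ is viewed as a function on $\gt$, $\gc$ or $\g$.
\end{itemize}

\section{Preliminary}\label{sec:prelim}

\subsection{The Adjoint Quotient}\label{ss:quotient}

Choose homogeneous generators $p_1,\dots,p_\ell$ of $\C[\g]^G$, of degrees $d_i$, that are eigenvectors of $\sigma$. They identify $L\gc=\{a\in\gc(\bK)\mid\tau a=\sigma a\}$ with $\prod_it^{\epsilon_i}\sK$ for some $\epsilon_i\in\mathbb Q$. Put
\[
\gc_r=\{a\in L\gc\mid\ord p_i(a)\ge d_ir\text{ for all }i\}.
\]
We regard a lattice such as $\gc_r$, $\g_{x,r}$ or $\gt_{w,r}$ as an affine space $\mathbb A^\infty$, whose coordinates are the coefficients of the series. Its Zariski topology is defined by polynomials in finitely many of these coordinates. The Nullstellensatz holds for $\mathbb A^\infty$, since there are countably many coordinates and $\C$ is uncountable. The closure $C_{w,r}$ is taken in $\gc_r$.

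Let $a\in L\gc$ with $\Delta(a)\neq0$, and choose $y\in\gt\otimes\bK$ above $a$. There is a unique $w\in\bW\sigma$ with $\tau y=wy$. Its $\bW$-conjugacy class is the \emph{type} of $a$, and of any $\gamma\in L\g$ above $a$. Conjugation by an element of $G(\bK)$ taking $y$ to $\gamma$ identifies $L\gt_w$ with the centralizer of $\gamma$ in $L\g$.

\begin{lemma}\label{lem:basic}
The following hold, also when $\C$ is replaced by an algebraically closed extension $k$.
\begin{enumerate}
\item For $y\in\gt\otimes\bK$ we have $\ord y=\min_i\ord p_i(y)/d_i$. In particular, a point of $\gc_r$ of type $[w]$ lies in $\chi(\gt_{w,r})$.
\item $\chi(\g_{x,r})\subset\gc_r$.
\item The map $\chi:L\g\to L\gc$ has a polynomial section $\kappa$. Regular semisimple elements with the same image are conjugate under $LG$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $p_i$ do not all vanish at the leading coefficient of $y$.

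(2) Each monomial of $p_i$ has total $T$-weight zero. See also \cite{Yan26}.

(3) The Kostant section attached to the pinning commutes with $\sigma$. The transporter between two regular semisimple elements with the same image is a torsor under a torus over $k(\!(t)\!)$, and such torsors are trivial.
\end{proof}

\subsection{Nilpotent Orbits}

The next lemma is a standard device; compare \cite{DeB02}. It reduces statements about the sets $\g_{\bO}$ to statements about lattices.

\begin{lemma}\label{lem:orbit}
For a nilpotent orbit $\bO\subset V_{x,r}$ there is $h\in X_*(T)^\sigma$ such that, for all small $\varepsilon>0$,
\[
\g_{\bO}=\Ad(\bP_x)\,\g_{x+\varepsilon h,\,r+2\varepsilon}.
\]
\end{lemma}

\begin{proof}
By the graded Jacobson--Morozov theorem, a point $e\in\bO$ belongs to an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $V_{x,r}\times V_{x,0}\times V_{x,-r}$; we take $h=0$ if $e=0$. After conjugation by $G_x$ we have $h\in X_*(T)^\sigma$. Let $U\subset V_{x,r}$ be the sum of the $h$-eigenspaces of weight at least $2$. By $\mathfrak{sl}_2$-theory, the orbit of $e$ under the parabolic subgroup of $G_x$ defined by $h$ is dense in $U$. Hence $\overline{\bO}=G_xU$. The preimage of $U$ in $\g_{x,r}$ is $\g_{x+\varepsilon h,r+2\varepsilon}$.
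\end{proof}

\subsection{Families with Constant Discriminant}

\begin{lemma}\label{lem:lift}
Let $a(u)$ be a point of $L\gc$ with coefficients in $R=\C[\![u]\!]$. Assume that the lowest non-zero coefficient of the series $\Delta(a(u))$ is a unit of $R$. If $y_0\in L\gt_w$ lies above $a(0)$, then for some $n$ there is $y(u)\in\gt\otimes R(\!(t^{1/n})\!)$ with
\[
y(0)=y_0,\qquad\chi(y(u))=a(u),\qquad\tau y(u)=wy(u).
\]
\end{lemma}

\begin{proof}
For $n$ divisible by the order of $\sigma$, the point $a(u)$ is a morphism from the spectrum of $\C[\![u,t^{1/n}]\!][t^{-1}]$ to the locus $\Delta\ne0$ in $\gc$. Over this locus, $\gt\to\gc$ is an \'etale $\bW$-torsor. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, its pull-back becomes trivial after enlarging $n$. Let $y(u)$ be the section through $y_0$. The two lifts $\tau y(u)$ and $wy(u)$ of $\sigma a(u)$ agree at $u=0$, so they are equal.
\end{proof}

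\begin{lemma}\label{lem:constant}
Let $S=Z\times\mathbb A^\infty$, with $Z$ an irreducible affine variety, and let $a:S\to\gc_r$ be a morphism on which $\Delta$ is not identically zero. The points where $\ord\Delta(a(s))$ is minimal form a dense open subset of $S$, and the type of $a(s)$ is constant on it.
\end{lemma}

\begin{proof}
If the minimum is $D$, the subset is defined by $(\Delta(a(s)))_D\neq0$. Any two of its points lie in the image of a smooth connected curve $S'\to S$. Apply Lemma~\ref{lem:lift} to the completions of $S'$ at these points. It shows that both have the same type as the geometric generic point of $S'$.
\end{proof}

\section{Construction of the Kazhdan--Lusztig Map: All Types}\label{sec:KL}

In this section $Y=\g_{x,r}$. Let $D$ be the least order of $\Delta$ on $Y$, and let $[w]$ be the type of the elements that attain it (Lemma~\ref{lem:constant}). These elements are dense in $Y$, so Lemma~\ref{lem:basic} gives
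\begin{equation}\label{eq:easy}
\chi(Y)\subset C_{w,r}.
\end{equation}
For the opposite inclusion we show that $\chi(Y)$ is closed, and that its general points can be moved within $\chi(Y)$ in every direction of $\gt_{w,r}$.

\subsection{Closedness}

\begin{proposition}\label{prop:closed}
The set $\chi(Y)$ is closed in $\gc_r$.
\end{proposition}

\begin{proof}
Let $k$ be an algebraic closure of the fraction field of the coordinate ring of $Y$. The tautological point $\xi\in Y(k)$ is regular semisimple. Let $A\subset k$ be the $\C$-algebra generated by the coefficients of $\chi(\xi)$. A point $a$ in the closure of $\chi(Y)$ is the same as a $\C$-algebra homomorphism $A\to\C$. By Chevalley's extension theorem, it extends to a homomorphism $R\to\C$, where $R\supset A$ is a valuation ring of $k$.

The element $\eta=\kappa(\chi(\xi))$ has coefficients in $R$. The condition $\Ad(g^{-1})\eta\in Y$ defines a closed sub-ind-scheme $X$ of $(LG/\bP_x)_R$. By Lemma~\ref{lem:basic}(3), $\eta$ and $\xi$ are conjugate, so $X$ has a $k$-point. This point lies in a Schubert variety, which is projective \cite{PR08}, and hence it extends to an $R$-point of $X$. Specializing along $R\to\C$, we find a conjugate of $\kappa(a)$ in $Y$. Thus $a\in\chi(Y)$.
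\end{proof}

\subsection{Tangent Directions}

Fix a non-degenerate symmetric form on $\g$ that is invariant under $G$ and $\sigma$. It induces $\sK$-valued forms on $L\g$ and on $L\gt_w$.

\begin{lemma}\label{lem:projection}
Let $\gamma\in L\g$ have type $[w]$, identify its centralizer with $L\gt_w$, and let $\pr:L\g\to L\gt_w$ be the orthogonal projection. Then $\pr(Y)\supset\gt_{w,r}$.
\end{lemma}

\begin{proof}
For a lattice $M$ in either space, let $M^\vee$ be the lattice of all $z$ in that space with $\langle z,M\rangle\subset t\sO$. The constant term of the form pairs the degrees $\rho$ and $-\rho$ perfectly. Hence $Y^\vee=\g_{x,(-r)+}$ and $\gt_{w,r}^\vee=\gt_{w,(-r)+}$. Our identification preserves $\chi$, so Lemma~\ref{lem:basic}(1) and (2) give
\[
\pr(Y)^\vee=L\gt_w\cap\g_{x,(-r)+}\ \subset\ \gt_{w,(-r)+}=\gt_{w,r}^\vee.
\]
Now take duals.
\end{proof}

\begin{proposition}\label{prop:dense}
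We have $\chi(\gt_{w,r})\subset\chi(Y)$.
\end{proposition}

\begin{proof}
Let $M$ be the preimage of $\chi(Y)$ in $\gt_{w,r}$. By Proposition~\ref{prop:closed}, it is the zero set of the functions $F\circ\chi$, where $F$ vanishes on $\chi(Y)$. Let $M^\circ\subset M$ be the subset where $(\Delta)_D\ne0$. It is non-empty by the choice of $w$. Let $J$ be the ideal of polynomial functions on $\gt_{w,r}$ that vanish on $M^\circ$. We claim that $J$ is stable under every directional derivative $\partial_v$, $v\in\gt_{w,r}$.

Take $y_0\in M^\circ$ and $\gamma\in Y$ with $\chi(\gamma)=\chi(y_0)$. By Lemma~\ref{lem:projection} there is $\eta\in Y$ with $\pr(\eta)=v$. Put $a(u)=\chi(\gamma+u\eta)$. Since the line $\gamma+u\eta$ lies in $Y$, the coefficients of $\Delta(a(u))$ below $t^D$ vanish. The coefficient of $t^D$ is a unit of $\C[\![u]\!]$. Lemma~\ref{lem:lift} gives a lift $y(u)$ through $y_0$, and by Lemma~\ref{lem:basic}(1) it is a $\C[\![u]\!]$-point of $\gt_{w,r}$.

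The differential $d\chi_\gamma$ kills $[L\g,\gamma]$, which is the kernel of $\pr$. Therefore
\[
d\chi_{y_0}(y'(0))=d\chi_\gamma(\eta)=d\chi_{y_0}(v).
\]
As $y_0$ is regular, $d\chi_{y_0}$ is injective on $\gt\otimes\bK$, and $y'(0)=v$.

Now let $f\in J$. The product $f\cdot(\Delta)_D$ vanishes on $M$. By the Nullstellensatz, one of its powers lies in the ideal generated by the $F\circ\chi$. These all vanish at $y(u)$, while $(\Delta)_D$ is a unit there. Hence $f(y(u))=0$, and differentiation gives $\partial_vf(y_0)=0$. This proves the claim.

A proper ideal of a polynomial ring over $\C$ that is stable under all partial derivatives is zero. So $M^\circ$ is dense in $\gt_{w,r}$, and $M=\gt_{w,r}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inclusion \eqref{eq:easy} and Propositions~\ref{prop:closed} and~\ref{prop:dense} give $\chi(Y)=C_{w,r}$. If also $\chi(Y)=C_{w',r}$, then $\chi(\gt_{w',r})$ meets the open subset of $\chi(Y)$ where $\ord\Delta=D$, so $[w']=[w]$. The criterion for non-emptiness follows from Lemma~\ref{lem:basic}(3).

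For (2), apply (1) to the lattice of Lemma~\ref{lem:orbit}. For small $\varepsilon$ we have $\gt_{w,r+2\varepsilon}=\gt_{w,r+}$ for all $w$. Finally, $\gamma$ has a conjugate in $\g_{\bO}$ exactly when $\RT_{x,r}(\gamma)$ contains an orbit lying in $\overline{\bO}$.
\end{proof}

Setting $t=1$ identifies $V_{x,r}$ with a subspace of $\g$.

\begin{corollary}\label{cor:Chevalley}
Let $[w]$ be the class attached to $\g_{x,r}$.
\begin{enumerate}
\item Take a basis of $\gt$ on which $w$ has the eigenvalues $e^{2\pi i\nu_j}$, with $r\le\nu_j<r+1$, and give the $j$-th coordinate the weight $\nu_j$. For $f\in\C[\g]^G$, the number $\ord_{\g_{x,r}}(f)$ is the least weight of a monomial of $f|_{\gt}$.
\item The subspace $V_{x,r}\subset\g$ and the $e^{2\pi ir}$-eigenspace of $w$ have the same image in $\gc$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) A lower bound on $\ord f$ is a closed condition, and $\gt_{w,r}=\bigoplus_jt^{\nu_j}\sO$ in this basis.

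(2) The morphism $\gc_r\to\gc$, $a\mapsto((p_i(a))_{d_ir})_i$, sends $\chi(\g_{x,r})$ onto the first image and $\chi(\gt_{w,r})$ onto the second. The second image is closed because $\gt\to\gc$ is finite.
\end{proof}

Part (2) attaches a canonical Weyl group class to every Vinberg representation. Such classes, found with the help of the usual Kazhdan--Lusztig map, appear in the classification of \cite{RLYG12}.

\section{Converse of Mazur's Inequality: Classical Types and \texorpdfstring{$G_2$}{G2}}\label{sec:classical}

By Theorem~\ref{thm:main}, it is enough to describe the sets $C_{w,r}$. We do so for every $w\in\bW\sigma$, whether or not it comes from a Moy--Prasad lattice. Until \S\ref{ss:G2}, the pair $(\g,\sigma)$ is as in Theorem~\ref{thm:classical}.

\subsection{Clusters of Eigenvalues}

Let $\Omega$ be the set of non-zero weights of the standard representation, so that $|\Omega|=N$. Let $\Gamma$ be the following group of transformations of $\bK$:
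\[
\langle\tau\rangle\ \text{ in type }A,\qquad\langle-\tau\rangle\ \text{ in type }{}^2A,\qquad\langle-1,\tau\rangle\ \text{ otherwise}.
\]
The \emph{eigenvalues} of $a\in L\gc$ are the roots of $\sum a_k\lambda^{N-k}$. They form a $\Gamma$-stable multiset. The group $\Gamma$ acts on the line $\C t^\nu$ through the group \eqref{eq:m}, whose order we now call $m_\nu$. The kernel does not contain $-1$, so it is generated by one element $\pm\tau^{n_\nu}$ with $n_\nu\ge1$. A \emph{cluster} of $a$ consists of all its eigenvalues with a given leading term $ct^\nu$, $c\ne0$.

\begin{lemma}\label{lem:cluster}
If $\lambda,\lambda'$ belong to a cluster of size $g$ with leading term $ct^\nu$, then
\[
\ord(\lambda-\lambda')\ge\nu+\frac1{gn_\nu}.
\]
\end{lemma}

\begin{proof}
The $g$ elements $\lambda/(ct^\nu)-1$ have positive order and are permuted by $\tau^{n_\nu}$. Their elementary symmetric functions therefore lie in the maximal ideal of $\C[\![t^{1/n_\nu}]\!]$. So each of them has order at least $1/(gn_\nu)$.
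\end{proof}

Fix $w$ and $r$. The relation $\tau(\omega(y))=\omega(wy)$ defines an action of $\Gamma$ on $\Omega$, and $y\mapsto(\omega(y))_\omega$ identifies $L\gt_w$ with the space of $\Gamma$-equivariant maps $\Omega\to\bK$. Choose representatives $\omega_i$ of the orbits. The stabilizer of $\omega_i$ is generated by an element $\pm\tau^{e_i}$ with $e_i\ge1$. As $y$ runs over $\gt_{w,r}$, the values $\omega_i(y)$ thus run independently over modules
\[
t^{\nu_i}\,\C[\![t^{1/e_i}]\!],\qquad\nu_i\ge r.
\]
Put $g_i=e_i/n_{\nu_i}$. We call $y\in\gt_{w,r}$ \emph{standard} if
\[
\omega_i(y)=c_it^{\nu_i}(1+t^{1/e_i})\qquad\text{for all }i,
\]
where the $c_i$ are non-zero and the monomials $c_it^{\nu_i}$ lie in distinct $\Gamma$-orbits.

\begin{lemma}\label{lem:standard}
All standard elements are regular and have the same value $D$ of $\ord\Delta$. If the eigenvalues of $a\in L\gc$ have the same leading terms as those of a standard element, then $\ord\Delta(a)\ge D$.
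\end{lemma}

\begin{proof}
The cluster of $\omega_i(y)$ is its orbit under the stabilizer of $t^{\nu_i}$. It consists of the elements $c_it^{\nu_i}(1+\zeta t^{1/e_i})$ with $\zeta^{g_i}=1$. So equality holds in Lemma~\ref{lem:cluster} for distinct members of this cluster, and likewise for its $\Gamma$-translates.

Every root is a multiple of a weight in $\Omega$ or a difference of two distinct such weights. The order of an eigenvalue is determined by its leading term, and so is the order of a difference of eigenvalues from distinct clusters. For differences within one cluster, Lemma~\ref{lem:cluster} shows that the standard elements give the least possible order.
\end{proof}

\subsection{Newton Polygons}

Let $P$ be the Newton polygon of the standard elements, and put
\[
\gc_P=\{a\in L\gc\mid\ord a_k\ge P(k)\text{ for all }k\}.
\]
Then $\chi(\gt_{w,r})\subset\gc_P\subset\gc_r$. For $a\in\gc_P$, let $\gr_P(a)$ be the vector of the coefficients $(a_k)_{P(k)}$. In types $D$ and ${}^2D$ we replace its last entry by $(\Pf)_{P(N)/2}$. With the usual basic invariants, $\gr_P$ is a coordinate projection of $\gc_P$, apart from entries that are constant.

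The pairs $(k,j)$ for which $\Gamma$-stability allows $t^j$ to occur in $a_k$ are those of a subgroup of $\Z\times\mathbb Q$, and this subgroup contains the vertices of $P$. On an edge $E=[k_0,k_1]$ of slope $\nu$, it follows that $(a_k)_{P(k)}=0$ unless $m_\nu$ divides $k-k_0$. So the polynomials $\gr_E(a)$ of \eqref{eq:gr} record all the $(a_k)_{P(k)}$. For a standard element,
\begin{equation}\label{eq:standard gr}
\gr_E(y)=\mathrm{const}\cdot\prod_{i:\,\nu_i=\nu}(X-c_i^{m_\nu})^{g_i}.
\end{equation}
Let $Z$ be the closure of $\gr_P(\chi(\gt_{w,r}))$. It is an irreducible affine variety.

\begin{proposition}\label{prop:leading}
We have $C_{w,r}=\{a\in\gc_P\mid\gr_P(a)\in Z\}$.
\end{proposition}

\begin{proof}
Call the right side $C'$. It is closed, it contains $C_{w,r}$, and it is isomorphic to $Z\times\mathbb A^\infty$. The vector $\gr_P(\chi(y))$ depends only on the coefficients $(\omega_i(y))_{\nu_i}$. Hence the values of $\gr_P$ at standard elements contain a dense open subset of $Z$. By the Newton--Puiseux theorem, a point $a\in C'$ above this subset has eigenvalues with the same leading terms as a standard element. Lemma~\ref{lem:standard} gives $\ord\Delta\ge D$ on a dense subset of $C'$, hence on all of $C'$.

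The minimum $D$ is attained by the standard elements, which have type $[w]$. By Lemma~\ref{lem:constant}, a dense open subset of $C'$ has type $[w]$. By Lemma~\ref{lem:basic}(1), this subset lies in $\chi(\gt_{w,r})$.
\end{proof}

\begin{corollary}\label{cor:classical Mazur}
A regular semisimple $\gamma$ that satisfies Mazur's inequality for $Y=\g_{x,r}$ has a conjugate in $Y$. The same holds for $\mathfrak{sl}_n$, split or twisted.
\end{corollary}

\begin{proof}
Write $\chi(Y)=C_{w,r}$. The inequalities for $f=a_k$ give $\chi(\gamma)\in\gc_P$. Let $\varphi$ be a polynomial vanishing on $Z$. Substitute $t^{-P(k)}a_k$ for its variables, and $t^{-P(N)/2}\Pf$ for the last one in types $D$ and ${}^2D$. The resulting invariant $f$ has $\ord_Y(f)>0$. So $\ord f(\gamma)>0$, which means that $\varphi$ vanishes at $\gr_P(\chi(\gamma))$. Thus $\chi(\gamma)\in C_{w,r}$.

For $\mathfrak{sl}_n$, the inequalities for $Y$ imply those for the corresponding lattice $Y'\supset Y$ of $\mathfrak{gl}_n$. An element of $Y'$ with the same characteristic polynomial as $\gamma$ has trace zero, and so lies in $Y$.
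\end{proof}

\begin{lemma}\label{lem:Z}
A point $a\in\gc_P$ satisfies $\gr_P(a)\in Z$, up to the sign of the Pfaffian, if and only if for every edge $E$, of slope $\nu$, there are $u_i,v_i\in\C$ with
\begin{equation}\label{eq:factor}
\gr_E(a)=\prod_{i:\,\nu_i=\nu}(u_iX-v_i)^{g_i}.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z'$ be the set of vectors $(b_0=1,b_1,\dots,b_N)$, supported on the indices used in \eqref{eq:gr}, whose edge polynomials have the form \eqref{eq:factor}. Squaring the Pfaffian is a finite map. So it suffices to show that $Z'$ is the closure of the set of vectors $((a_k)_{P(k)})_k$ of standard elements.

The polynomials \eqref{eq:factor} form the cone over the image of a product of projective lines, so $Z'$ is closed. By \eqref{eq:standard gr}, it contains the vectors of the standard elements, and these are dense among the points of $Z'$ with all $u_i,v_i\neq0$.

It remains to approximate an arbitrary point of $Z'$ by points with all $u_i,v_i\ne0$. We treat the edges from left to right. Suppose that the coefficient $b_{k_0}=\prod u_i^{g_i}$ at the left end of $E$ has been replaced by a nearby non-zero number $b'$. Choose non-zero $u_i'$ near $u_i$ with $\prod(u_i')^{g_i}=b'$. To do so, rescale one $u_i$ if none vanishes, and otherwise give all the vanishing $u_i$ one common small value. Choose any non-zero $v_i'$ near $v_i$. The coefficient at the right end of $E$ is now replaced by a nearby non-zero number, and we continue.
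\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
Write $\chi(\g_{x,r})=C_{w,r}$. The polygon $P$ and the multiplicities $g_i$ above are then those of a general element of $\g_{x,r}$. The polynomial $a_k(\sum\xi_j\beta_j)$ in the $\xi_j$ has coefficients of order at least $P(k)$. Hence $\gr_E$ depends only on the $\xi_j$ modulo $t$, and $P$ is the polygon of the statement.

The lattice has a basis of matrices of rank at most $2$, formed from $\sigma$-eigenvectors that are root vectors, combinations of two root vectors exchanged by $\sigma$, or diagonal. For split $\mathfrak{gl}_n$ it has a basis of matrices of rank $1$. In such a basis, $\gr_E(\xi)\in\C[\xi_j,X]$ has degree at most $2$, respectively $1$, in each $\xi_j$. A root of generic multiplicity $g$ gives an irreducible factor of this polynomial of multiplicity $g$. That factor involves some $\xi_j$, since the root is non-zero and is rescaled when $\xi$ is. So all $g_i\le2$, and all $g_i=1$ for split $\mathfrak{gl}_n$.

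Condition \eqref{eq:factor} is now condition (2) of the theorem. In types $D$ and ${}^2D$, the outer involution changes the sign of the Pfaffian and fixes the $a_k$. We conclude by Proposition~\ref{prop:leading} and Lemma~\ref{lem:Z}.
\end{proof}

\subsection{Type A and Examples}

\begin{corollary}\label{cor:GL}
Let $\g=\mathfrak{gl}_n$, $\sigma=1$, $x=(x_1,\dots,x_n)$ and $r>0$. Put
\[
\mu_k=\min_{\substack{S\subset\{1,\dots,n\}\\|S|=k}}\ \max_{\rho\in\mathbb R}\ \#\{(i,j)\in S\times\Z\mid\rho\le x_i+j<\rho+r\}.
\]
A regular semisimple $\gamma$ has a conjugate in $\g_{x,r}$ if and only if $\ord a_k\ge\mu_k$ for all $k$.
\end{corollary}

\begin{proof}
Since all $g_i=1$, we only have to show that $\mu_k$ is the least order of $a_k$ on $\g_{x,r}$. Place $(i,j)$ at the position $x_i+j$. A term of the principal minor on $S$, together with an allowed power of $t$ for each entry, is a periodic permutation of $S\times\Z$ that moves every point forward by at least $r$. The total exponent of $t$ is the number of points carried across any fixed cut of the line. Distinct terms are distinct monomials in the entries, so they do not cancel for a general element.

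All the points in $[\rho,\rho+r)$ cross the cut just before $\rho+r$. So the exponent is at least the maximum $\mu$ in the formula for this $S$. Conversely, list the points periodically in increasing order and shift the list by $\mu$ steps. This moves each point by at least $r$ and has exponent $\mu$.
\end{proof}

\begin{example}\label{ex:two}
Take $n=4$, $x=(0,0,\frac12,\frac12)$ and $r=0$, so that $V_{x,0}=\mathfrak{gl}_2\times\mathfrak{gl}_2$. By Lemma~\ref{lem:orbit} and Corollary~\ref{cor:GL}, the bounds $(\mu_k)$ are $(1,1,2,2)$ for the zero orbit. They are $(1,1,1,2)$ for each of the orbits $([2],[1^2])$ and $([1^2],[2])$. An element with characteristic polynomial $(\lambda^3-t)(\lambda-t)$ therefore has both of these as minimal reduction types.
\end{example}

\begin{example}
Square conditions occur in type C too. Take $\mathfrak{sp}_4$, $x=(\frac12,0)$ and $r=\frac12$. Then $V_{x,r}=\C^2\otimes\C^2$, and its elements have scalar square in the standard representation. So $P$ has one edge, with $l_E=2$ and $q_E=1$. The fiber $X_{x,r}(\gamma)$ is non-empty if and only if $\ord a_2\ge1$ and $\ord(a_2^2-4a_4)\ge3$.
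\end{example}

\subsection{Type \texorpdfstring{$G_2$}{G2}}\label{ss:G2}

\begin{proposition}\label{prop:G2}
In type $G_2$, every $C_{w,r}$ is defined by lower bounds on the orders of two suitable basic invariants $p,q$.
\end{proposition}

\begin{proof}
Suppose that $w$ is a rotation. In isotropic coordinates $(z,z')$ take $p=zz'$ and $q=z^6+z'^6$. We may assume $\gt_{w,r}=t^\nu\sO\oplus t^{\nu'}\sO$, with $\nu\le\nu'$ and $6\nu,\ \nu+\nu'\in\Z$. On this lattice $\ord p\ge\nu+\nu'$ and $\ord q\ge6\nu$. For general $(p,q)$ with these bounds, Hensel's lemma gives a root $\theta\in\sK$ of $\theta^2-q\theta+p^6$ of order $6\nu$. Then $(\theta^{1/6},p\,\theta^{-1/6})$ is a preimage of $(p,q)$ in $\gt_{w,r}$.

Suppose that $w$ is a reflection. Both its eigenlines are mirrors of $\bW$. In orthonormal coordinates $(z,z')$ along them take $p=z^2+z'^2$ and $q=z'^2(3z^2-z'^2)^2$. We may assume $\gt_{w,r}=t^\nu\sO\oplus t^{\nu+1/2}\sO$ with $2\nu\in\Z$. On this lattice $\ord p\ge2\nu$ and $\ord q\ge6\nu+1$. When both bounds are attained, Hensel's lemma gives a root $\theta\in\sK$ of $\theta(3p-4\theta)^2=q$ of order $2\nu+1$. Then $(\sqrt{p-\theta},\sqrt\theta)$ is a preimage in $\gt_{w,r}$.
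\end{proof}

\section{Converse of Mazur's Inequality: The Remaining Types}\label{sec:exceptional}

Ishii \cite{Ish08} showed that an inequality between two divisorial valuations need not give an inclusion between the corresponding sets of arcs. The same phenomenon occurs in the types ${}^3D_4$, $F_4$, $E_6$, ${}^2E_6$, $E_7$ and $E_8$. Its source is the cusp in the discriminant of the Shephard--Todd groups $G_4$ and $G_8$. We proceed in three steps.

\begin{itemize}
\item[\textbf{Step 1.}] From a regular element of order $m=3$ or $4$ we construct $w\in\bW\sigma$ with $w^m=1$.
\item[\textbf{Step 2.}] We find a lattice $\g_{x,1/m}$ whose class is $[w]$, and compute the least order $D$ of $\Delta$ on it.
\item[\textbf{Step 3.}] We construct an element that satisfies Mazur's inequality and has $\ord\Delta=D$, but whose type is not $[w]$.
\end{itemize}

\subsection{Regular Elements}\label{ss:regular}

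Put $\zeta=e^{2\pi i/m}$, with $m$ as in the table below. Let $c\in\bW\sigma$ be an element whose $\zeta$-eigenspace $\ga\subset\gt$ contains a regular vector; then $c^m=1$. By Springer \cite{Spr74}, such an element exists, and its centralizer $\bW_c$ in $\bW$ acts faithfully on $\ga$ as the reflection group listed. The mirrors of $\bW_c$ are exactly the intersections of $\ga$ with the root hyperplanes \cite{LS99}.
\[
\begin{array}{c|cccccc}
\text{type}&{}^3D_4&E_6&E_7&E_8&F_4&{}^2E_6\\\hline
m&3&3&3&3&4&4\\
|\Phi|&24&72&126&240&48&72\\
\bW_c&G_4&G_{25}&G_{26}&G_{32}&G_8&G_8\\
\text{orbits of mirrors}&4&12&12+9&40&6&6
\end{array}
\]
We use the following standard facts \cite{LT09}. The group $\bW_c$ has a parabolic subgroup $\bW_0$ of rank two, of type $G_4$ if $m=3$ and $G_8$ if $m=4$. This subgroup has $2(m-1)$ mirrors. They form one $\bW_0$-orbit, and each is fixed by a reflection of order $m$. The degrees of $\bW_0$ are $(4,6)$, respectively $(8,12)$, and $2m$ is a regular number for it. In type ${}^2E_6$, the eigenvalues of $c$ are $i$, $-i$ and $-1$.

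Fix a mirror $H\subset\ga$ of $\bW_0$, and let $\Phi_H$ be the set of roots vanishing on $H$. Let $s\in\bW_0$ be the reflection that fixes $H$ and has an eigenvector $v\in\ga$ of eigenvalue $\zeta$. Put
\[
w=s^{-1}c.
\]
Then $w^m=1$. Moreover $w$ acts by $\zeta$ on $H$ and fixes $v$.

\begin{lemma}\label{lem:split}
The element $s$ lies in the Weyl group of $\Phi_H$, and $w$ acts trivially on $\Phi_H$.
\end{lemma}

\begin{proof}
The first assertion is Steinberg's fixed point theorem. The mirrors of $\bW_c$ partition $\Phi$, so the table gives $|\Phi_H|=6$ in types ${}^3D_4$, $E_6$ and $E_8$. It gives $8$ in type $F_4$ and $12$ in type ${}^2E_6$. In type $E_7$ the mirror $H$ lies in the orbit of size $12$. So $126-12|\Phi_H|$ is a positive multiple of $9$, and since $|\Phi_H|$ is even, it equals $6$. The Weyl group of $\Phi_H$ contains an element of order $m$. Hence $\Phi_H$ is $A_2$ when $m=3$, is $B_2$ in type $F_4$, and is $A_3$ in type ${}^2E_6$.

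No root of $\Phi_H$ vanishes on $v$, because $\ga=H\oplus\C v$ contains a regular vector. Since $w$ fixes $v$, it preserves a chamber of $\Phi_H$ and acts by a diagram automorphism. For $A_2$ this automorphism is trivial because $w^3=1$. For $B_2$ it is trivial because $w$ preserves lengths. If it were non-trivial for $A_3$, then $c$ would act on the span of the coroots as the negative of a permutation. This span contains $v$, so the permutation would be a $4$-cycle, and $c$ would have the eigenvalue $1$. That is not the case.
\end{proof}

\subsection{The Lattice}

Put
\[
D=\frac{|\Phi|}m+\Bigl(1-\frac1m\Bigr)|\Phi_H|.
\]

\begin{proposition}\label{prop:lattice}
There is a point $x$ such that $\chi(\g_{x,1/m})=C_{w,1/m}$ and the least order of $\Delta$ on $\g_{x,1/m}$ is $D$.
\end{proposition}

\begin{proof}
Let $\gm\supset\gt$ be the Levi subalgebra with roots $\Phi_H$. Lift $w$ to an automorphism $\theta\in\Ad(G)\sigma$ of finite order. By Lemma~\ref{lem:split}, it acts on $[\gm,\gm]$ as an element of finite order of the torus generated by the coroots of $\Phi_H$, and it commutes with that torus. Correcting $\theta$ by this element, we may assume that it is trivial on $[\gm,\gm]$. It acts as $c$ on the center of $\gm$, so its $\zeta$-eigenspace in $\gm$ is $H$.

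The automorphism $\theta$ is $G$-conjugate to $\exp(2\pi ix)\sigma$ for some $x\in X_*(T)^\sigma\otimes\mathbb Q$; see \cite{RLYG12}. This conjugation, combined with $\Ad(t^x)$, identifies $\g_{x,1/m}$ with
\[
Y=\{\gamma\in\g\otimes\bK\mid\tau\gamma=\theta\gamma,\ \ord\gamma\ge1/m\}
\]
and preserves $\chi$.

For general $h\in H$ we have $\g=\gm\oplus[\g,h]$. So the $\zeta$-eigenspace of $\theta$ in $\g$ is $H\oplus[\g^\theta,h]$, and a general vector of it is conjugate under $\exp(\g^\theta)$ to such an $h$. A general $\gamma\in Y$ is thus conjugate to an element of $Y$ with leading term $t^{1/m}h$. Conjugating successively by elements $\exp(t^\rho\xi)$, with $\rho>0$ and $\theta\xi=e^{2\pi i\rho}\xi$, we remove its components in $[\g,h]$ order by order. The limit lies in $Y\cap(\gm\otimes\bK)$. Its component in $[\gm,\gm]$ has only integral powers of $t$, and so has order at least $1$. On its eigenvalues, the roots in $\Phi_H$ therefore have order at least $1$, and the others have order $1/m$.

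It follows that $\ord\Delta\ge D$ on $Y$. Equality holds at $t^{1/m}h+tv\in Y$, which has type $[w]$. By Section~\ref{sec:KL}, $\chi(Y)=C_{w,1/m}$.
\end{proof}

\subsection{The Counterexample}

Write $\ga=\ga^{\bW_0}\oplus\ga_0$, where $\ga_0$ is the reflection representation of $\bW_0$. Choose a general $h_0\in\ga^{\bW_0}$. The mirrors of $\bW_c$ through $h_0$ are exactly those of $\bW_0$. Choose $b\in\bW_0$ and a $\bW_0$-regular vector $h_1\in\ga_0$ with $bh_1=e^{\pi i/m}h_1$. Put
\[
y=t^{1/m}\bigl(h_0+t^{1/2m}h_1\bigr).
\]
Then $\tau y=cb\,y$, so $\chi(y)\in L\gc$. Let $\gamma=\kappa(\chi(y))$.

\begin{proposition}\label{prop:counter}
The element $\gamma$ is regular semisimple and satisfies Mazur's inequality for the lattice $\g_{x,1/m}$ of Proposition~\ref{prop:lattice}, but it has no conjugate in that lattice.
\end{proposition}

\begin{proof}
A root has order $1/m+1/2m$ on $y$ if it vanishes on a mirror of $\bW_0$, and order $1/m$ otherwise. Hence
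\[
\ord\Delta(\gamma)=\frac{|\Phi|}m+\frac{2(m-1)}{2m}\,|\Phi_H|=D.
\]
If $\gamma$ had a conjugate in $\g_{x,1/m}$, its type would be $[w]$ by Lemma~\ref{lem:constant}. But its type is $[cb]$, and $(cb)^mh_1=-h_1$, whereas $w^m=1$.

Now let $f\in\bK[\g]^G$. Multiplying by a power of $t$, we may assume that its least order on $\g_{x,1/m}$ is zero, and we must show $\ord f(y)\ge0$. For $z\in\ga$ write
\[
f(t^{1/m}z)=\sum_\rho t^\rho\varphi_\rho(z),\qquad\varphi_\rho\in\C[\ga]^{\bW_0}.
\]
For $h\in H$ and $u\in\C$, expand $\varphi_\rho(h+uv)=\sum_j\varphi_{\rho,j}(h)u^j$. The element $t^{1/m}h+tuv$ lies in $\gt_{w,1/m}$, so
\[
f(t^{1/m}h+tuv)=\sum_{\rho,j}t^{\rho+j(1-1/m)}\varphi_{\rho,j}(h)\,u^j
\]
has non-negative order for all $h$ and $u$. Terms with the same power of $t$ carry different powers of $u$. Hence $\varphi_{\rho,j}=0$ whenever $\rho+j(1-1/m)<0$.

Let $\varphi_\rho\ne0$, and let $j$ be its order of vanishing along $H$. We have shown that $j(1-1/m)\ge-\rho$. Since $\varphi_\rho$ is $\bW_0$-invariant, it vanishes to order $j$ along all $2(m-1)$ mirrors of $\bW_0$. So it is divisible by the $j$-th power of the product of their equations. Each equation has order $1/2m$ at $h_0+t^{1/2m}h_1$, and therefore
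\[
\ord\varphi_\rho\bigl(h_0+t^{1/2m}h_1\bigr)\ \ge\ j\cdot\frac{2(m-1)}{2m}\ \ge\ -\rho.
\]
Summing over $\rho$ gives $\ord f(y)\ge0$.
\end{proof}

\begin{proposition}\label{prop:E6}
In type $E_6$, let $\bO\subset V_{0,0}=\g$ be the orbit $2A_2$. The element $\gamma$ satisfies Mazur's inequality for $\g_{\bO}$, but has no reduction type in $\overline{\bO}$.
\end{proposition}

\begin{proof}
Here $\gt=\ga\oplus\overline{\ga}$. The eigenvalues of $w$ are $\zeta,\bar\zeta,1$, each twice. The element $w$ fixes $\Phi_H$, so it is a Coxeter element of the Levi subalgebra $\mathfrak l$ of type $2A_2$ whose roots are orthogonal to $\Phi_H$. The Kostant section of $\mathfrak l$ lifts each point of $\chi(\gt_{w,1/3})$ to an element of $\mathfrak l[\![t]\!]$ whose reduction is regular nilpotent in $\mathfrak l$. Thus $C_{w,1/3}\subset\chi(\g_{\bO})$, and Mazur's inequality follows from Proposition~\ref{prop:counter}.

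The regular element $b\in G_4$ has the eigenvalues $e^{\pi i/3}$ and $-1$ on $\ga_0$. So $cb$ has the eigenvalues $\zeta,-1,-\zeta$ on $\ga$, and has no fixed vector in $\gt$. We have $D=28$. By the dimension formula \cite{KL88,Bez96}, the affine Springer fiber of $\gamma$ in the affine flag variety has dimension $(28-6)/2=11$. A reduction in $\overline{\bO}$ would embed in it a Springer fiber of dimension at least $(72-\dim\bO)/2$. This equals $12$, since $\dim\bO=48$ \cite{CM93}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Mazur}]
Corollary~\ref{cor:classical Mazur} and Proposition~\ref{prop:G2}, together with Theorem~\ref{thm:main}, show that (2) implies (1). Lemma~\ref{lem:orbit} extends this to the sets $\g_{\bO}$. The types not listed in (2) are the six of \S\ref{ss:regular}, and in each of them Proposition~\ref{prop:counter} contradicts (1). The last assertion is Proposition~\ref{prop:E6}.
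\end{proof}

\end{document}
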